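\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Hp}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\de}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\def\Re{{\sf Re}\,}
\def\Im{{\sf Im}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Carath\'eodory and Kobayashi metrics]{The Carath\'eodory and Kobayashi metrics differ on the universal Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Carath\'eodory and Kobayashi metrics differ at every point of every Teichm\"uller space of dimension at least four. This covers all infinite dimensional Teichm\"uller spaces, in particular the universal one. Moreover, for surfaces with non-empty ideal boundary, the quadratic differentials which come from Carath\'eodory extremal functions of maximal derivative form a nowhere dense set. Both results follow from a local obstruction, found by slice reduction to the unit disc.
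\end{abstract}

\maketitle

\section{Introduction}

The Carath\'eodory and Kobayashi metrics are the smallest and the largest invariant metrics for which the Schwarz-Pick lemma holds. By Lempert's theorem \cite{Le} they agree on convex domains of $\C^n$, and by \cite{DTV} on convex domains of any complex Banach space. It is an old problem, going back to the work of Royden \cite{Ro} and Earle \cite{Ea}, to decide on which Teichm\"uller spaces they agree.

We first fix the notation (see \cite{Ga, GL} for background). Let $S$ be a hyperbolic Riemann surface. Let $M(S)$ be the open unit ball in the space of essentially bounded Beltrami differentials on $S$. The {\sl Teichm\"uller space} $\T(S)$ is the quotient of $M(S)$ by the quasiconformal self-maps of $S$ which are homotopic to the identity relative to the ideal boundary. It is a complex Banach manifold, and the quotient map $\mu\mapsto[\mu]$ is a holomorphic split submersion. Its dimension is finite exactly when $S$ is a compact surface with finitely many points removed. For the unit disc $\D$ one obtains the {\sl universal Teichm\"uller space} $\T(\D)$. We always regard functions on $\T(S)$ as functions on $M(S)$.

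Let $Q(S)$ be the space of holomorphic quadratic differentials on $S$ with $\|q\|:=\int_S|q|<\infty$. The Carath\'eodory and Teichm\"uller lengths of the tangent vector at $[0]$ represented by a bounded Beltrami differential $\nu$ are
\begin{align*}
\gamma(\nu)&:=\sup\{|dF_0(\nu)|: F:\T(S)\to\D \hbox{ holomorphic},\ F(0)=0\},\\
\kappa(\nu)&:=\sup\Big\{\Big|\int_S\nu q\Big|: q\in Q(S),\ \|q\|=1\Big\}.
\end{align*}
At other points they are defined by changing the base surface.

\begin{theorem}[Royden \cite{Ro}, Gardiner \cite{Ga}]\label{RG}
The Kobayashi metric and distance of $\T(S)$ are the Teichm\"uller metric and distance.
\end{theorem}

Thus $\gamma\leq\kappa$. Kra \cite{Kra} proved that equality holds along the Teichm\"uller discs of differentials whose zeros all have even order. Markovic \cite{Ma} proved that $\gamma\neq\kappa$ for closed surfaces of genus at least two and for the five-punctured sphere, and the same is true in every finite dimension greater than one (see Gekhtman and Markovic \cite{GM}). Recently Y.~Lin and Markovic \cite{LM} treated arbitrary Riemann surfaces, leaving open seven infinite dimensional spaces. Among them are those of the disc, the punctured disc and the annulus. Note that the argument of \cite{Ma} averages an extremal function over Dehn twists, and a simply connected surface has none.

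Our main result settles all the remaining cases.

\begin{theorem}\label{main}
Let $S$ be a hyperbolic Riemann surface with $4\leq\dim\T(S)\leq\infty$. Then at every point $X\in\T(S)$ there is a tangent vector whose Carath\'eodory length is strictly smaller than its Kobayashi length. Moreover, there is $Y\in\T(S)$ whose Carath\'eodory distance from $X$ is strictly smaller than its Kobayashi distance from $X$.
\end{theorem}

The proof does not use \cite{Ma, GM, LM}. Adding the results of \cite{Ma,GM} in dimensions two and three, we get the complete answer.

\begin{corollary}\label{complete}
For a hyperbolic Riemann surface $S$ the following are equivalent:
\begin{enumerate}
\item the Carath\'eodory and Kobayashi distances of $\T(S)$ coincide,
\item $\T(S)$ is biholomorphic to a convex domain in a complex Banach space,
\item $\dim\T(S)\leq1$.
\end{enumerate}
\end{corollary}

We point out that equality of the invariant distances on $\T(\D)$ was asserted in \cite{Kru}. That assertion is incompatible with Theorem \ref{main}.

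To describe where equality fails, we use the following notion.

\begin{definition}
Let $q\in Q(S)\setminus\{0\}$. A {\sl projection for $q$} is a holomorphic function $F:\T(S)\to\D$ such that $F(0)=0$ and $dF_0(\nu)=\|q\|^{-1}\int_S\nu q$ for all $\nu$.
\end{definition}

A projection is a left inverse of the Teichm\"uller disc $\lambda\mapsto[\lambda|q|/q]$, so it plays the role of the Lempert projection onto a complex geodesic. If $\gamma=\kappa$ at $[0]$, every $q\neq0$ has one (Lemma \ref{duality}). We show that a simple zero lying close to a double zero rules this out, whatever the rest of the surface looks like.

\begin{theorem}\label{local}
There is an absolute constant $R_*$ with the following property. Let $S$ be a hyperbolic Riemann surface and $q\in Q(S)$. Suppose that in some holomorphic chart, whose image is a disc containing $\{|z|\leq R_*\}$,
\begin{equation}\label{model}
q=c\,(z-1)^2(z+2)\,dz^2,\qquad c\in\C\setminus\{0\}.
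\end{equation}
Then there is no projection for $q$.
\end{theorem}

For instance, $(z-a)^2(z+2a)\,dz^2\in Q(\D)$ has no projection if $0<|a|<1/R_*$. On the disc, and on any surface with a border, this is the typical situation:

\begin{theorem}\label{generic}
If $S$ has non-empty ideal boundary, then the differentials which have no projection form an open dense subset of $Q(S)\setminus\{0\}$.
\end{theorem}

Our method is adapted from the slice reduction which Bracci and Shoikhet \cite{BS}, following \cite{BCD}, use for infinitesimal generators in the unit ball. They restrict to complex geodesics, apply the projection, and read off constraints on jets from the Berkson-Porta formula and the Julia-Wolff-Carath\'eodory theorem in one variable. Here the unknown is the projection itself, and we slice it along complex geodesics of the ball $M(S)$. In Section \ref{sec-slice} this produces infinitesimal generators of the disc, and with them an $L^2$ bound for the second jet of $F$. In Section \ref{sec-double} we combine that bound with Julia's inequality to determine $F$ and $dF$ along the deformation which moves a double zero. In Section \ref{sec-triple} we move the double zero into the simple one, and find that the Hessian of $F$ cannot be symmetric there. The plan of determining an extremal function on a family, and then following the family up to a collision of singularities, is due to Markovic \cite{Ma}. The family, the reason for its rigidity and the final obstruction are different here. Section \ref{sec-proofs} contains the remaining proofs and two examples.

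\section{Teichm\"uller spaces and projections}

The only property of the Teichm\"uller equivalence needed for Theorem \ref{local} is the following standard one. By a {\sl coordinate disc} we mean a round disc, relatively compact in a holomorphic chart.

\begin{lemma}\label{locality}
Let $V\subset S$ be a coordinate disc, and let $\mu_1,\mu_2\in M(S)$ agree outside $V$. Suppose that on $V$ they are the Beltrami coefficients of quasiconformal maps $f_1,f_2:\C\to\C$ which agree on $\de V$. Then $[\mu_1]=[\mu_2]$.
\end{lemma}

\begin{proof}
Extend $f_2^{-1}\circ f_1:\overline V\to\overline V$ by the identity. This gives a quasiconformal self-map of $S$ which pulls $\mu_2$ back to $\mu_1$. Since $V$ is a disc, it is homotopic to the identity relative to $S\setminus V$.
\end{proof}

In infinite dimension the cotangent space of $\T(S)$ is larger than $Q(S)$, so the existence of projections needs an argument.

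\begin{lemma}\label{duality}
\begin{enumerate}
\item The differentials which have a projection form a closed subset of $Q(S)\setminus\{0\}$.
\item If some $q\in Q(S)\setminus\{0\}$ has no projection, then $\gamma(\nu)<\kappa(\nu)$ for some compactly supported $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the set of holomorphic $F:\T(S)\to\D$ with $F(0)=0$. It is convex and balanced. By Tychonoff's theorem and Cauchy's estimates, it is compact for pointwise convergence, and $F\mapsto dF_0(\nu)$ is continuous on it for each $\nu$. Taking a cluster point of projections gives (1).

(2) Normalize $\|q\|=1$. Let $L_c$ be the space of bounded Beltrami differentials with compact support. The restrictions $dF_0|_{L_c}$, $F\in\mathcal H$, form a compact convex balanced set of linear functionals, for pointwise convergence on $L_c$. If $\gamma=\kappa$ on $L_c$, then $|\int\nu q|\leq\gamma(\nu)$ on $L_c$. By the Hahn-Banach theorem there is $F\in\mathcal H$ with $dF_0(\nu)=\int\nu q$ for all $\nu\in L_c$.

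Let now $\|\nu\|_\infty\leq1$, and let $E\subset S$ be compact. The Schwarz lemma on $M(S)$ gives $\|dF_0\|\leq1$. Testing on $1_E|q|/q+e^{i\theta}1_{S\setminus E}\nu$, we find
\[
|dF_0(1_{S\setminus E}\nu)|\leq1-\int_E|q|.
\]
As $E$ exhausts $S$, we obtain $dF_0(\nu)=\int\nu q$. Hence $F$ is a projection for $q$.
\end{proof}

\section{Slice reduction of projections}\label{sec-slice}

In this section and the next, $\|q\|=1$ and $F$ is a projection for $q$. Let $dA=|q|$, a probability measure on $S$. We identify a function $m\in L^\infty(S)$ with the Beltrami differential $m|q|/q$. This is $m\,d\bar u/du$ in any local coordinate $u$ with $q=du^2$. Then $M(S)$ becomes the unit ball $B$ of $L^\infty(S)$, and
\[
F:B\to\D,\qquad F(0)=0,\qquad dF_0(m)=\int m\,dA.
\]
A {\sl slice} of $F$ is its composition with a holomorphic disc in $B$. By the Schwarz lemma, the slice along the constants is the identity: $F(\lambda)=\lambda$ for $\lambda\in\D$. Functions on polydiscs with this property were studied by Knese \cite{Kn} and in \cite{Ma,GM}.

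\begin{lemma}\label{real}
Let $G:B\to\D$ be holomorphic with $G(\lambda)=\lambda$ for all $\lambda\in\D$. Then $dG_\lambda$ does not depend on $\lambda\in\D$, and it is real on real functions.
\end{lemma}

\begin{proof}
Let $T_\lambda(m):=(m+\lambda)/(1+\bar\lambda m)$, which acts on both $B$ and $\D$. The function $T_\lambda^{-1}\circ G\circ T_\lambda$ vanishes at $0$ and has differential $dG_\lambda$ there. Hence $\|dG_\lambda\|\leq1$. Also $dG_\lambda(1)=1$. For a real function $h$ and $t\in\R$ we get
\[
|1+it\,dG_\lambda(h)|\leq\|1+ith\|_\infty=1+O(t^2).
\]
Therefore $dG_\lambda(h)$ is real. Being holomorphic in $\lambda$, it is constant.
\end{proof}

Next we show that a change of $m$ on a set of small area has little effect on $F$. Let $\rho(\lambda,\lambda'):=|\lambda-\lambda'|/|1-\bar\lambda\lambda'|$.

\begin{lemma}\label{area}
Let $\lambda\in\D$, $k\in(0,1)$ and $m\in B$. Suppose that $\rho(\lambda,m)\leq k$ almost everywhere and $m=\lambda$ outside a measurable set $E$. Then
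\[
\rho(\lambda,F(m))\leq\frac{k}{1-k}\,A(E).
\]
\end{lemma}

\begin{proof}
We only use that $F:B\to\D$, $F(0)=0$ and $dF_0=\int\cdot\,dA$. By Lemma \ref{real} these properties are preserved under conjugation by $T_\lambda$, so we can assume $\lambda=0$. For $s,t\in\D$ set
\[
f(s,t):=F\big(sm/k+t1_{S\setminus E}\big),\qquad b(s):=\frac{\de f}{\de t}(s,0).
\]
Then $|b|\leq1$ and $b(0)=1-A(E)$. Let $s\in[0,1)$. Harnack's inequality for $1-\Re b$ gives
\[
1-|b(s)|\leq A(E)\,\frac{1+s}{1-s}.
\]
The slices $\zeta\mapsto f(T_s(\zeta),e^{i\theta}\zeta)$ have derivative of modulus at most $1$ at the origin, for all $\theta$. Hence
\[
(1-s^2)\Big|\frac{\de f}{\de s}(s,0)\Big|+|b(s)|\leq1.
\]
Thus $|\frac{\de f}{\de s}(s,0)|\leq A(E)(1-s)^{-2}$. Integrating over $[0,k]$ ends the proof.
\end{proof}

Let $F_2(m):=\frac12d^2F_0(m,m)$. We bound it by turning a family of slices into an infinitesimal generator.

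\begin{proposition}\label{jet}
$|F_2(m)|\leq2\int|m|^2\,dA$ for all $m\in L^\infty(S)$.
\end{proposition}

\begin{proof}
Let $h\in L^\infty(S)$ be real, with mean $h_0:=\int h\,dA$. For $\eps\in\R$ consider the slice
\[
f_\eps(\lambda):=e^{-i\eps h_0}F(\lambda e^{i\eps h}),
\]
which is a self-map of $\D$ fixing $0$. Expanding $F$ at the constant $\lambda$ and using Lemma \ref{real}, we find $f_\eps(\lambda)=\lambda-\eps^2\lambda P(\lambda)+O(\eps^3)$, where
\[
P(\lambda):=\frac12\Big(\int h^2\,dA-h_0^2\Big)+\frac\lambda2\,d^2F_\lambda(h,h).
\]
Since $|f_\eps(\lambda)|\leq|\lambda|$, we have $\Re P\geq0$. In other words, $-\lambda P(\lambda)$ is an infinitesimal generator, written in Berkson-Porta form \cite{BP}. Carath\'eodory's inequality $|P'(0)|\leq2\Re P(0)$ now gives $|F_2(h)|\leq\int h^2\,dA$.

For $m=h_1+ih_2$, with $h_1,h_2$ real, apply this to each term of
\[
F_2(m)=F_2(h_1)-F_2(h_2)+\tfrac i2\big(F_2(h_1+h_2)-F_2(h_1-h_2)\big).\qedhere
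\]
\end{proof}

\section{Rigidity of projections at a double zero}\label{sec-double}

Assume that $q$ has a zero of order two at a point of $S$. There is a coordinate $\xi$ centered at that point such that $q=du^2$ with $u=\xi^2$. Fix a small coordinate disc $V=\{|\xi|^2<r\}$. A {\sl cut-off} is a smooth real function $\chi$ on the $u$-plane, compactly supported in $\{|u|<r\}$ and equal to $1$ near $0$.

If $\delta\in\C$ and $|\delta|\,\|\nabla\chi\|_\infty<\frac12$, then $U(u):=u+\delta\chi(u)$ is a quasiconformal diffeomorphism of the plane with $U(0)=\delta$. Define $m_\delta\in B$ by
\begin{equation}\label{mdelta}
m_\delta:=\frac{\delta\chi_{\bar u}}{1+\delta\chi_u}\quad\hbox{on }V,\qquad m_\delta:=0\quad\hbox{on }S\setminus V.
\end{equation}
On $V$ this is the Beltrami coefficient of the quasiconformal map $\xi\mapsto\sqrt{U(\xi^2)-\delta}$. The values of that map on $\de V$ do not depend on $\chi$. So, by Lemma \ref{locality}, the germ at $0$ of $\delta\mapsto[m_\delta]$ does not depend on $\chi$. This is the familiar Schiffer variation, or relative period deformation, which moves a zero of a flat surface.

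\begin{proposition}\label{rigid}
For all small $\delta\in\C$,
\begin{enumerate}
\item $F(m_\delta)=0$,
\item $dF_{m_\delta}(\nu)=\int_S\nu q$ for every bounded Beltrami differential $\nu$ which vanishes on $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f(\delta):=F(m_\delta)$, which is holomorphic near $0$.

{\sl Step 1: $f(\delta)=O(\delta^3)$.} On $V$ the measure $dA$ is the pull-back of the Lebesgue measure of the $u$-plane, so $\int_V\chi_{\bar u}\,dA=0$. Since $\chi$ is real, \eqref{mdelta} gives
\[
f(\delta)=\delta^2\Big(F_2(\chi_{\bar u})-\int_V|\chi_{\bar u}|^2\,dA\Big)+O(\delta^3).
\]
By Proposition \ref{jet}, $|f''(0)|\leq6\int_V|\chi_{\bar u}|^2\,dA$. The left-hand side does not depend on $\chi$. The right-hand side can be made arbitrarily small, because a point has zero capacity in the plane. Hence $f''(0)=0$.

{\sl Step 2: a slice with a boundary regular fixed point.} From now on $\chi$ is a fixed radial cut-off and $|\delta|\,\|\nabla\chi\|_\infty<\frac12$. In this step $\delta$ is real. Write $u=x+iy$. Let $\Hp$ be the upper half-plane and let
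\[
C:\Hp\to\D,\qquad C(\tau):=\frac{1+i\tau}{1-i\tau},
\]
so that $C(\tau)$ is the Beltrami coefficient of $x+\tau y$. For every $\tau\in\Hp$, the map $U_\tau:=x+\delta\chi+\tau y$ is a quasiconformal diffeomorphism of the plane, because $1+\delta\chi_x>0$. Its Beltrami coefficient is
\begin{equation}\label{ntau}
n_\tau:=C\Big(\frac{\tau+\delta\chi_y}{1+\delta\chi_x}\Big).
\end{equation}
We regard $n_\tau$ as an element of $B$, equal to $C(\tau)$ outside $V$. Note that $n_i=m_\delta$. The corresponding slice
\[
\phi:\Hp\to\Hp,\qquad \phi(\tau):=C^{-1}(F(n_\tau)),
\]
is holomorphic.

Let $t\geq1$, take $\tau=it$, and replace $\chi(x,y)$ by the cut-off $\chi(x,ty)$. The new map $U_{it}$ is still a quasiconformal diffeomorphism sending $0$ to $\delta$, and it is unchanged on $\{|u|=r\}$. Its Beltrami coefficient is
\[
\tilde n_t=C\Big(t\,\frac{i+\delta\chi_y(x,ty)}{1+\delta\chi_x(x,ty)}\Big).
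\]
Lemma \ref{locality}, applied to the two maps $\sqrt{U_{it}(\xi^2)-\delta}$, shows that $F(n_{it})=F(\tilde n_t)$. Dilations are isometries of $\Hp$, so $\rho(C(it),\tilde n_t)\leq k$ with $k<1$ independent of $t$. Moreover $\tilde n_t=C(it)$ outside a set of area $O(1/t)$. By Lemma \ref{area}, the hyperbolic distance between $\phi(it)$ and $it$ tends to $0$ as $t\to\infty$. Thus $\phi$ has angular derivative $1$ at infinity, and Julia's inequality gives
\begin{equation}\label{julia}
\Im\phi(\tau)\geq\Im\tau\qquad\forall\tau\in\Hp.
\end{equation}
Now $C$ maps $\{\Im\tau\geq1\}$ into $\{\Re\lambda\leq0\}$. Taking $\tau=i$, we obtain $\Re f(\delta)\leq0$.

{\sl Step 3: proof of {\rm (1)}.} Let $\delta=|\delta|e^{i\theta}$. The substitution
\begin{equation}\label{rotate}
(q,F,u,\delta)\longmapsto(e^{-2i\theta}q,\ e^{-2i\theta}F,\ e^{-i\theta}u,\ |\delta|)
\end{equation}
preserves all our hypotheses, as well as the Beltrami differential represented by $m_\delta$. Hence Step 2 gives $\Re(e^{-2i\theta}f(\delta))\leq0$, that is, $\Re(f(\delta)/\delta^2)\leq0$. By Step 1, the function $f(\delta)/\delta^2$ is holomorphic and vanishes at $0$. By the maximum principle, $f\equiv0$.

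{\sl Step 4: proof of {\rm (2)}.} Let $\delta$ be real again. By (1) we have $\phi(i)=i$, so \eqref{julia} forces $\phi(\tau)\equiv\tau$. Define a holomorphic map $\Psi:B\to B$ by
\[
\Psi(m):=C\Big(\frac{C^{-1}(m)+\delta\chi_y}{1+\delta\chi_x}\Big)\quad\hbox{on }V,\qquad\Psi(m):=m\quad\hbox{on }S\setminus V.
\]
By \eqref{ntau}, $F(\Psi(\lambda))=\lambda$ for all $\lambda\in\D$. Let $h$ be a bounded real function vanishing on $V$. Then $\Psi(sh)=m_\delta+sh$ for small $s$. Lemma \ref{real}, applied to $F\circ\Psi$, shows that $dF_{m_\delta}(h|q|/q)$ is real.

This number is unchanged by \eqref{rotate}, so it is real for all small complex $\delta$. Since it is holomorphic in $\delta$, it equals its value at $\delta=0$, which is $\int h\,dA$. Now (2) follows by complex linearity.
\end{proof}

\section{Second order jets at a triple zero}\label{sec-triple}

For $p=(\al,\beta)\in\C^2$ let $Q_p(w):=w^3+\al w+\beta$. The cubics with a multiple root form the cusp
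\[
p(a):=(-3a^2,2a^3),\qquad Q_{p(a)}(w)=(w-a)^2(w+2a).
\]
We let $p$ vary in the bidisc $W:=\{|\al|<13,\ |\beta|<17\}$, which contains $p(a)$ for $|a|<2$. Near infinity,
\begin{equation}\label{sqrt}
\sqrt{Q_p}=w^{3/2}+\frac\al2w^{-1/2}+\frac\beta2w^{-3/2}-\frac{\al^2}8w^{-5/2}-\frac{\al\beta}4w^{-7/2}+\cdots.
\end{equation}
Integrating term by term, we get the primitive
\begin{equation}\label{prim}
I_p=\frac25w^{5/2}+\al w^{1/2}-\beta w^{-1/2}+\frac{\al^2}{12}w^{-3/2}+\frac{\al\beta}{10}w^{-5/2}+\cdots.
\end{equation}
We can write $I_p=\frac25J_p^{5/2}$, where $J_p(w)=w+O(1/w)$ is single valued. Set $g_p:=J_p^{-1}\circ J_{p(1)}$. There are absolute constants $R_0\geq3$ and $C_0$ such that $g_p(z)$ is holomorphic in $(p,z)\in W\times\{|z|>R_0\}$ and $|g_p(z)-z|\leq C_0/|z|$. By construction,
\begin{equation}\label{iso}
I_p\circ g_p=I_{p(1)},\qquad (Q_p\circ g_p)\,(g_p')^2=Q_{p(1)}.
\end{equation}

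The map $g_p$ is the only germ $z+O(1/z)$ satisfying the second equation in \eqref{iso}. Indeed, two different solutions would give, after conjugation by $J_p$, a germ $g(w)=w+bw^{-n}+\cdots$ with $b\neq0$, $n\geq1$ and $g^3(g')^2=w^3$. This is impossible, because $g^3(g')^2=w^3+(3-2n)bw^{2-n}+\cdots$.

Fix a smooth function $\eta:\C\to[0,1]$ with $\eta=0$ on $\{|z|\leq1\}$ and $\eta=1$ on $\{|z|\geq2\}$. Put
\[
f_p(z):=z+\eta(z/R)\,(g_p(z)-z).
\]
We fix an absolute constant $R>2R_0$ so large that the real differential of $f_p(z)-z$ has norm at most $1/4$ for all $z\in\C$ and $p\in W$. Then $f_p$ is a quasiconformal diffeomorphism of $\C$. Its Beltrami coefficient $\mu_p$ is supported in $\{|z|\leq2R\}$ and depends holomorphically on $p$. We set $R_*:=5R$.

In the rest of this section, $q$ is as in Theorem \ref{local} with $\|q\|=1$, and we assume by contradiction that $F$ is a projection for $q$. Through the chart, we regard $\mu_p$ as an element of $M(S)$.

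\begin{lemma}\label{cusp}
Let $\nu$ be a bounded Beltrami differential supported in $\{3R/2+R\leq|z|\leq5R\}$. Then $dF_{\mu_{p(a)}}(\nu)=\int_S\nu q$ for all $|a|<2$.
\end{lemma}

\begin{proof}
Apply the construction of Section \ref{sec-double} at the double zero $z=1$, with $\overline V\subset\{|z-1|<1\}$. Extend $q$ to the whole $z$-plane by \eqref{model}. Let $w_\delta(z)=z+O(1/z)$ be the quasiconformal map of the plane whose Beltrami differential is the one represented by $m_\delta$. By the Ahlfors-Bers theorem, $a(\delta):=w_\delta(1)$ is holomorphic in $\delta$, and $a(0)=1$.

The differential which equals $dU^2$ on $V$ and $q$ elsewhere is holomorphic for the complex structure defined by $m_\delta$. It has a double zero at $1$, where $\sqrt{U-\delta}$ is a holomorphic coordinate, a simple zero at $-2$, and no other zeros. Its push-forward by $w_\delta$ is entire and equals $c\,(w^3+O(w))\,dw^2$ at infinity. Therefore the push-forward is $c\,Q_{p(a(\delta))}\,dw^2$. By the uniqueness noted above and the identity theorem,
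\begin{equation}\label{same}
w_\delta=g_{p(a(\delta))}\qquad\hbox{on }\{|z|>R_0\}.
\end{equation}

We claim that $a(\delta)\neq1$ for small $\delta\neq0$. If $a(\delta)=1$, then $w_\delta$ is the identity near infinity, hence outside $V$. So it maps $V$ onto itself. The functions $u\circ w_\delta$ and $U-\delta$ are holomorphic on $V$ for the new structure. They vanish at $1$, and their differentials have the same square. Thus they agree up to sign. On $\de V$ this reads $u=\pm(u-\delta)$, and so $\delta=0$. This proves the claim.

It follows that the values $a(\delta)$ fill a neighborhood of $1$. By \eqref{same} and Lemma \ref{locality}, applied on $\{|z|<2R\}$, for small $s$ we have
\[
F(\mu_{p(a(\delta))}+s\nu)=F(m_\delta+s\nu).
\]
Now Proposition \ref{rigid}.(2) gives the statement for $a$ near $1$. Since $dF_{\mu_{p(a)}}(\nu)$ is holomorphic in $a$, the statement holds for all $|a|<2$.
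\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Consider the holomorphic function $H(p):=F(\mu_p)$ on $W$. We compute its differential at a point $p_0=p(a)$ of the cusp, $|a|<2$. A dot denotes the derivative at $p_0$ with respect to $\al$ or $\beta$.

Let $\eta_1(z):=\eta(2z/5R)$, which vanishes for $|z|\leq5R/2$ and equals $1$ for $|z|\geq5R$. For $p$ near $p_0$ the map
\[
\tilde f_p:=f_{p_0}+\eta_1\,(g_p-g_{p_0})
\]
is quasiconformal and agrees with $f_p$ on $\{|z|\geq5R\}$. By Lemma \ref{locality}, $H(p)$ is the value of $F$ at the Beltrami coefficient of $\tilde f_p$. At $p_0$ this coefficient equals $\mu_{p_0}$. Its derivative there is $(\eta_1)_{\bar z}\,\dot g/g_{p_0}'$, to which Lemma \ref{cusp} applies. By Stokes' theorem,
\[
\dot H=c\int(\eta_1)_{\bar z}\,\frac{\dot g}{g_{p_0}'}\,Q_{p(1)}\,dx\,dy
=\frac c{2i}\int_{|z|=5R}\frac{\dot g}{g_{p_0}'}\,Q_{p(1)}\,dz,
\]
where now $z=x+iy$. Differentiating the first equation in \eqref{iso} gives $\dot g=-(\dot I/\sqrt{Q_{p_0}})\circ g_{p_0}$. Using the second equation and the change of variable $w=g_{p_0}(z)$, we obtain
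\[
\dot H=-\frac c{2i}\oint\dot I\,\sqrt{Q_{p_0}}\,dw,
\]
where the integral is taken over a large circle. By \eqref{sqrt} and \eqref{prim}, the coefficients of $w^{-1}$ in $\frac{\de I_p}{\de\al}\sqrt{Q_p}$ and in $\frac{\de I_p}{\de\beta}\sqrt{Q_p}$ are, respectively,
\[
\frac\beta2+\frac\beta{10}=\frac35\,\beta\qquad\hbox{and}\qquad-\frac\al2+\frac\al{10}=-\frac25\,\al.
\]
Hence, for $|a|<2$,
\begin{equation}\label{final}
\frac{\de H}{\de\al}(-3a^2,2a^3)=-\frac{3\pi c}5\,(2a^3),\qquad
\frac{\de H}{\de\beta}(-3a^2,2a^3)=\frac{2\pi c}5\,(-3a^2).
\end{equation}
Any function $K$ holomorphic near $0\in\C^2$ satisfies
\[
K(-3a^2,2a^3)=K(0)-3a^2\,\frac{\de K}{\de\al}(0)+2a^3\,\frac{\de K}{\de\beta}(0)+O(a^4).
\]
Compare the coefficients of $a^3$ in the first equation of \eqref{final}, and those of $a^2$ in the second. We find
\[
\frac{\de^2H}{\de\beta\,\de\al}(0)=-\frac{3\pi c}5,\qquad\frac{\de^2H}{\de\al\,\de\beta}(0)=\frac{2\pi c}5.
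\]
Therefore $c=0$, a contradiction.
\end{proof}

\section{Differentials with no projection}\label{sec-proofs}

It remains to find differentials of the form \eqref{model}. We use the versality of the standard unfolding of $w^5$ (see \cite{Lev} or \cite[\S8]{AGV}), which states the following. Let $h(z,\eps)$ be holomorphic near $0\in\C^2$, and let $h(\cdot,0)$ vanish to order exactly five at $0$. Then there is a holomorphic germ $w(z,\eps)$, with $w(0,0)=0$ and $\frac{\de w}{\de z}(0,0)\neq0$, such that
\begin{equation}\label{versal}
h=w^5+\sum_{j=0}^3h_j(\eps)\,w^j,
\end{equation}
where the $h_j$ are holomorphic and vanish at $0$.

\begin{proposition}\label{split}
Let $q\in Q(S)$ have a zero of order exactly three at $x_0\in S$. Suppose that there are $q_0,q_1,q_2\in Q(S)$ whose $2$-jets at $x_0$ are linearly independent. Then $q$ is a limit in $Q(S)$ of non-zero differentials which have no projection.
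\end{proposition}

\begin{proof}
Let $z$ be a coordinate centered at $x_0$. We require that $q^\eps:=q+\sum_kc_k(\eps)q_k$ have zero remainder upon division by $z(z-\eps)^2$. This is a linear system for the $c_k$, holomorphic in $\eps$, which is invertible and homogeneous at $\eps=0$. So it has a holomorphic solution with $c_k(0)=0$. Then $q^\eps\to q$ as $\eps\to0$, and
\[
q^\eps=z(z-\eps)^2e(z,\eps)^2\,dz^2,
\]
with $e$ holomorphic and $e(0,0)\neq0$. Term by term integration gives
\[
\int_0^z\sqrt{q^\eps}=\frac25\,z^{3/2}\,k(z,\eps).
\]
Here $k$ is holomorphic, $k(\cdot,0)$ has a simple zero at $0$, and $k(0,\eps)\neq0$ for small $\eps\neq0$.

Apply \eqref{versal} to $h:=z^3k^2$. For small $\eps\neq0$, the function $h(\cdot,\eps)$ has one triple zero and one double zero near the origin, and they are distinct. The roots of the polynomial \eqref{versal} have sum zero. Hence $h=(w+2a)^3(w-3a)^2$, where $a\neq0$ and $a\to0$ as $\eps\to0$. It follows that
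\[
q^\eps=\Big(\frac25\,d\sqrt h\Big)^2=(w-a)^2(w+2a)\,dw^2
\]
on a disc $\{|w|<r\}$, with $r$ independent of $\eps$. In the coordinate $w/a$ this is \eqref{model} with $c=a^5$, on a disc of radius $r/|a|$. Theorem \ref{local} applies for all small $\eps\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After changing the base surface we can assume $X=[0]$. Since $\dim Q(S)\geq4$, we can choose four linearly independent elements of $Q(S)$. Their Wronskian in a local coordinate does not vanish identically. At a point $x_0$ where it is non-zero, every $3$-jet is the jet of an element of $Q(S)$. By Proposition \ref{split} and Lemma \ref{duality}.(2), there is $\nu$ with $\gamma(\nu)<\kappa(\nu)$.

As $t\to0^+$, the Carath\'eodory distance between $[0]$ and $[t\nu]$ is $t\gamma(\nu)+O(t^2)$, by Cauchy's estimates. The Teichm\"uller distance is $t\kappa(\nu)+o(t)$ (see \cite{Ga}). By Theorem \ref{RG}, we can take $Y=[t\nu]$ with $t$ small.
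\end{proof}

\begin{proof}[Proof of Corollary \ref{complete}]
If (3) holds, $\T(S)$ is a point or a disc, so (2) holds. By \cite{DTV}, (2) implies (1). Finally, (1) fails in dimension at least four by Theorem \ref{main}, and in dimensions two and three by \cite{Ma,GM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Openness is Lemma \ref{duality}.(1). To prove density, write $S=\Hp/\Gamma$. Since the ideal boundary is non-empty, we can assume that a half-disc $N:=\Hp\cap\{|z|<r\}$ is disjoint from its images under the non-trivial elements of $\Gamma$. For $k=0,\ldots,3$ and $j\geq1$ let
\[
\psi_k(\zeta):=\frac{(\zeta-i)^k}{(\zeta+i)^7},\qquad\psi_{k,j}:=j^2\psi_k(jz)\,dz^2,\qquad q_{k,j}:=\sum_{g\in\Gamma}g^*\psi_{k,j}.
\]
Each $\psi_k$ is integrable on $\Hp$. Hence the Poincar\'e series $q_{k,j}$ belong to $Q(S)$, with norms bounded independently of $j$. Moreover,
\[
\int_N|q_{k,j}-\psi_{k,j}|\leq\int_{\Hp\setminus N}|\psi_{k,j}|\longrightarrow0\qquad\hbox{as }j\to\infty.
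\]
So, in the coordinate $\zeta=jz$, the differentials $q_{k,j}$ tend to $\psi_k\,d\zeta^2$ locally uniformly on $\Hp$. In the same coordinate, any fixed $q\in Q(S)$ tends to $0$ locally uniformly, because it is integrable on $N$.

The function $\psi_k$ vanishes to order exactly $k$ at $i$. Therefore, given $\eps>0$, there are numbers $c_{k,j}\to0$ such that, for large $j$, the differential
\[
q+\eps\,q_{3,j}+\sum_{k=0}^2c_{k,j}\,q_{k,j}
\]
satisfies the hypotheses of Proposition \ref{split} at the point $\zeta=i$. Its distance from $q$ is $O(\eps)+o(1)$, and density follows.
\end{proof}

\subsection{Two examples and some open questions}

A point of $\T(\D)$ is the same as a univalent function $z+b_1/z+b_2/z^2+\cdots$ on $\{|z|>1\}$ which has a quasiconformal extension to the plane. The coefficients $b_n$ are holomorphic on $\T(\D)$, and $d(b_n)_0(\nu)=\frac1\pi\int_\D\nu z^{n-1}\,dx\,dy$. Thus our results can be compared with classical coefficient estimates (see \cite{Du}).

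\begin{example}
By Grunsky's inequality $|b_3+\frac12b_1^2|\leq\frac12$, the function $2b_3+b_1^2$ is a projection for $z^2dz^2$. Up to a rescaling of $\delta$, the deformation of Section \ref{sec-double} is
\[
\sqrt{z^2-\delta}=z-\frac{\delta}{2z}-\frac{\delta^2}{8z^3}-\cdots.
\]
On it $2b_3+b_1^2$ vanishes, as Proposition \ref{rigid} requires. The function $2b_3$ has the same differential at the origin but does not vanish on it. So it cannot be a projection, and we recover the failure of the bound $|b_3|\leq\frac12$, known from Garabedian and Schiffer \cite{GS}.
\end{example}

\begin{example}
By Schiffer's inequality $|b_2|\leq\frac23$, the function $\frac32b_2$ is a projection for $z\,dz^2$. Hence a simple zero is not an obstruction by itself, and the double zero cannot be dropped from Theorem \ref{local}.
\end{example}

In finite dimension, $q$ has a projection if and only if its Teichm\"uller disc is a holomorphic retract. It is conjectured in \cite{GM} that this happens only when all zeros of $q$ in $S$ have even order. Theorem \ref{local} confirms this for the differentials to which it applies, but we do not prove the conjecture in general. The second example shows that the same criterion is false for $\T(\D)$, and we do not know what should replace it. We also do not know whether Theorem \ref{generic} holds for every $S$ with $\dim\T(S)=\infty$.

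\end{document}
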